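\documentclass[10pt, reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{intcoro}[intthm]{Corollary}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Ll}{\mathbb{L}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\BBB}{\mathscr{B}}
\newcommand{\GGG}{\mathscr{G}}
\newcommand{\HHH}{\mathscr{H}}
\newcommand{\MMM}{\mathscr{M}}
\newcommand{\TTT}{\mathscr{T}}
\newcommand{\ZZZ}{\mathscr{Z}}
\newcommand{\mfd}{\mathfrak{d}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfj}{\mathfrak{j}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
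\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfz}{\mathfrak{z}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\title[Uniform bounds for Galois images]{Uniform bounds for Galois images of Abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Theorems of Zarhin, of Cadoret, Hui and Tamagawa, and of Baril Boudreau and Petersen describe the Galois action on the torsion of an Abelian variety over a function field of characteristic $p$. They give semisimplicity modulo $\ell$, the Tate conjecture modulo $\ell$ and the existence of homotheties, with exceptional primes and constants that depend on the Abelian variety. We remove this dependence for function fields of curves. The geometric statements and the homothety theorem hold with constants that depend only on $p$, on the dimension of the variety and on the gonality of the curve. No assumption is made on the reduction, the endomorphisms or the monodromy. As an application, we prove the Frey--Mazur conjecture over these fields in every dimension.
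\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and previous work}

Fix a prime number $p$, put $k=\ol{\Ff}_p$ and let $\Ll$ be the set of the other primes. Consider an Abelian variety $A$ over a field $K$ of characteristic $p$. For $\ell\in\Ll$ the absolute Galois group $\Gal(K)$ acts on the Tate modules $T_\ell(A)$ and $V_\ell(A)=T_\ell(A)\otimes\Qq$. We write $G_{A,\ell}(K)$ for its image, $\mfg_{A,\ell}$ for the Lie algebra of the image, $\GGG_{A,\ell}$ for its Zariski closure and $C_{A,\ell}(K)$ for the group of homotheties that it contains.

Over a number field, the homotheties in the Galois image form an open subgroup of $\Zz_\ell^\times$ by Bogomolov \cite{Bo}, and Serre \cite{Se86} bounded their index independently of $\ell$. Zarhin \cite{Za07} showed that both statements can fail in positive characteristic. Following \cite{BP1}, we say that $A$ satisfies {\bf condition (H)} if every $\mfg_{A,\ell}$ contains the scalars. If $K$ has constant field $\Ff_q$, let $\HHH^{(q)}_{A,\ell}$ be the group of homotheties whose square lies in the closure of $q^\Zz$ in $\Zz_\ell^\times$. The Weil pairing confines $C_{A,\ell}(K)$ to this group.

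\begin{thm}{\bf (Baril Boudreau--Petersen \cite[Corollary E]{BP1})}\label{thm:BP}
Let $K$ be finitely generated with constant field $\Ff_q$, and let $A/K$ satisfy condition \textup{(H)}. Then $[\HHH^{(q)}_{A,\ell}:C_{A,\ell}(K)]$ is bounded, for $\ell\in\Ll$, by a constant depending on $A/K$.
\end{thm}

Outside a finite set of primes their bound depends only on $\dim A$, but that set depends on $A/K$. In \cite{BP2} they replace homotheties by central elements when condition (H) fails. Both papers contain applications to the Geyer--Jarden conjecture, of which Chen \cite{Chen} has since announced a full proof. The second basic theorem of the subject has the same shape.

\begin{thm}{\bf (Zarhin \cite{Za14}, Cadoret--Hui--Tamagawa \cite{CHT})}\label{thm:ZCHT}
Let $K$ be finitely generated over $\Ff_p$ or over $k$, and let $A/K$ be an Abelian variety. For all $\ell$ outside a finite set depending on $A/K$, the $\Gal(K)$-module $A[\ell]$ is semisimple and its endomorphisms lift to Galois equivariant endomorphisms of $T_\ell(A)$.
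\end{thm}

One expects that such statements hold uniformly in $A$. Over number fields this expectation includes the torsion conjecture, the Frey--Mazur conjecture and Coleman's conjecture; see R\'emond \cite{Re} and Orr, Skorobogatov and Zarhin \cite{OSZ} for the relations between them. Over function fields, Cojocaru and Hall \cite{CH} proved a uniform open image theorem for elliptic curves. Bakker and Tsimerman \cite{BT} proved the Frey--Mazur conjecture for elliptic curves in characteristic zero, and Sajadi \cite{Sa} proved it for semistable elliptic curves in any characteristic. Looper and Yap \cite{LY} proved the torsion conjecture in characteristic zero. Gao and Gu \cite{GG} gave another proof and treated elliptic curves in characteristic $p$. In positive characteristic the works just quoted are confined to dimension one.

The purpose of this paper is to make Theorems \ref{thm:BP} and \ref{thm:ZCHT} uniform, for all Abelian varieties over function fields of curves.

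\subsection{Main results}

Let $K$ be the function field of a curve over $k$ or over a finite field. The group $\Gal(K)$ acts semisimply on $\End(V_\ell(A))$. Hence there is a unique equivariant projector
$$P_{A,\ell}:\End(V_\ell(A))\to\End_{\Gal(K)}(V_\ell(A)).$$

\begin{defi}\label{def:d}
Let $d_\ell(A/K)$ be the least power of $\ell$ whose product with $P_{A,\ell}$ preserves $\End(T_\ell(A))$. We put $d(A/K):=\prod_{\ell\in\Ll}d_\ell(A/K)$.
\end{defi}

The product is finite. It plays for the Galois image the role that the order of a finite group plays in Maschke's theorem.

\begin{intthm}(Theorem \ref{thm:main})\label{int:A}
For all $g,\gamma\ge1$ there is an integer $c_0=c_0(g,\gamma,p)\ge1$ with the following property. If $K$ is the function field of a curve over $k$ of gonality at most $\gamma$ and $A/K$ is an Abelian variety of dimension at most $g$, then $d(A/K)$ divides $c_0$.
\end{intthm}

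\begin{intcoro}(Corollary \ref{coro:maschke})\label{int:B}
There is an integer $c_1=c_1(g,\gamma,p)\ge1$ such that the following hold for all $K$ as in Theorem \ref{int:A} and all Abelian varieties $A,A'$ over $K$ of dimension at most $g$.
\begin{enumerate}
\item[(a)] The $\Gal(K)$-module $A[\ell]$ is semisimple for every $\ell\in\Ll$ not dividing $c_1$.
\item[(b)] For all $\ell\in\Ll$ and $m\ge1$, the integer $c_1$ kills the cokernel of
$$\Hom_{\Gal(K)}(T_\ell(A),T_\ell(A'))\to\Hom_{\Gal(K)}(A[\ell^m],A'[\ell^m]).$$
\end{enumerate}
\end{intcoro}

We deduce the uniform version of Theorem \ref{thm:BP}. There is no exceptional set of primes, and the constant does not depend on $q$. Let $\ZZZ^\circ_{A,\ell}$ be the connected center of $\GGG^\circ_{A,\ell}$.

\begin{intthm}(Theorem \ref{thm:homotheties})\label{int:C}
There is an integer $c_2=c_2(g,\gamma,p)\ge1$ with the following property. Let $K$ be a global function field with constant field $\Ff_q\subset k$ such that $kK$ has gonality at most $\gamma$. Let $A/K$ have dimension at most $g$, and let $\ell\in\Ll$.
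\begin{enumerate}
\item[(a)] The groups $G_{A,\ell}(kK)$ and $G_{A,\ell}(K)\cap\ZZZ^\circ_{A,\ell}(\Qq_\ell)$ generate a subgroup of index at most $c_2$ in $G_{A,\ell}(K)$.
\item[(b)] If $A$ satisfies condition \textup{(H)}, then the homothety $q^{c_2}$ lies in $G_{A,\ell}(K)$, and $[\HHH^{(q)}_{A,\ell}:C_{A,\ell}(K)]\le4c_2$.
\end{enumerate}
\end{intthm}

These results include varieties with everywhere good reduction, with wild ramification, with a non-ordinary generic fibre, and varieties whose monodromy representation is a tensor product. They have two limitations. The constants are not effective and they depend on $p$. Moreover, we do not bound uniformly the index of the whole Galois image in the $\Zz_\ell$-points of its Zariski closure, which would be the full analogue of Serre's uniformity question.

We outline the proof of Theorem \ref{int:A}. By Weil restriction $K=k(t)$, and we use induction on $\dim\mfg_{A,\ell}$. A sequence of counterexamples gives a Zariski dense sequence of rational curves on a variety $Z$ that carries an Abelian scheme.

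In Section \ref{sec:height} we choose the counterexamples within their isogeny classes in such a way that the heights of these curves are bounded by the ramification of the adjoint representations. The use of Harder--Narasimhan filtrations to lower the height by an isogeny follows R\"ossler \cite{Ro} and Yuan \cite{Yu}.

In Section \ref{sec:ram} we show that an irreducible local system on $Z$ which acquires an invariant vector on each curve is only slightly ramified along the curves, compared with their heights. The reason is that in a cover of high level the ramification can occur only on a small proportion of the sheets. Gaining positivity in a tower goes back to Nadel \cite{Na}, and the count of sections is of the kind used by McKinnon and Roth \cite{MR}.

It follows that a non-trivial normal factor of the monodromy of $Z$ commutes with all the new invariants. In Section \ref{sec:factor} we construct a family of Abelian varieties in which this factor has been removed, so that the induction hypothesis applies. The construction uses Hecke orbits and the action of a stabilizer on a formal neighbourhood, as in Chai's work \cite{Chai}.

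\subsection{An application}

The Frey--Mazur conjecture predicts that the $\ell$-torsion of an elliptic curve determines its isogeny class once $\ell$ exceeds a bound depending only on the ground field. We prove this in all dimensions.

\begin{intthm}(Theorem \ref{thm:FM})\label{int:D}
Let $A$ and $A'$ be Abelian varieties of dimension $g$ over a field $K$, and suppose that the $\Gal(K)$-modules $A[\ell]$ and $A'[\ell]$ are isomorphic.
\begin{enumerate}
\item[(a)] If $[K:k(t)]\le\gamma$ and $\ell$ exceeds a constant depending only on $g,\gamma,p$, then the $\Gal(K)$-modules $T_\ell(A)$ and $T_\ell(A')$ are isomorphic.
\item[(b)] If $[K:\Ff_q(t)]\le\gamma$ and $\ell$ exceeds a constant depending only on $g,\gamma,q$, then $A$ and $A'$ are isogenous over $K$.
\end{enumerate}
\end{intthm}

Constant elliptic curves show that one cannot conclude isogeny in (a), and that the constant in (b) must depend on $q$.

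\subsection{Notation and Conventions}

Varieties are integral and quasi-projective over $k$, and each comes with a projective embedding. If $L$ is the function field of a smooth projective curve $C$ and $x\in Z(L)$, then $h(x)$ is the degree of the resulting map from $C$ to projective space. A morphism of varieties multiplies heights at most by a constant. For a dominant generically finite morphism the reverse inequality also holds, outside a proper closed subset. A sequence of points, or of curves, is {\bf generic} in $Z$ if every proper closed subset contains only finitely many of its terms. Lifts of a generic sequence along a dominant generically finite morphism are generic. We pass to subsequences without changing notation.

We let $N$ be the product of the primes in $\{3,5,7\}\setminus\{p\}$. In each dimension, $\AAA$ denotes the moduli space over $k$ of principally polarized Abelian varieties with symplectic level $N$ structure. We write $\End^0$ for $\End\otimes\Qq$ and $\mu$ for normalized Haar measures. The zero set of an analytic function on a compact $\ell$-adic Lie group has measure zero unless it has an interior point.

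\section{Preliminaries on monodromy groups}\label{sec:prelim}

Let $\BBB$ be an Abelian scheme over a smooth variety $Z$, with Tate modules $T_\ell\subset V_\ell$. Let $\MMM_\ell$ be the Zariski closure of the image of $\pi_1(Z)$ and $\mfm_\ell$ its Lie algebra. Choose a model of $\BBB/Z$ over a finite field, and let $\MMM_\ell^{\mathrm{ar}}$ be the identity component of its arithmetic monodromy group.

\begin{fact}\label{fact:mono}
\begin{enumerate}
\item[(a)] The arithmetic and the geometric fundamental group act semisimply on $V_\ell$. The group $\MMM_\ell^\circ$ is semisimple, it is the derived group of $\MMM_\ell^{\mathrm{ar}}$, and the image of $\pi_1(Z)$ is open in $\MMM_\ell(\Qq_\ell)$. This is due to Zarhin and Deligne; see \cite[Facts 2.3, 2.4 and Lemma 2.17]{BP1}.
\item[(b)] The ranks and dimensions of these groups do not depend on $\ell$ by Chin \cite{Chin}; see \cite[Theorem 4.2]{BP1}.
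\item[(c)] If $\BBB[N]$ is constant, then all $\MMM_\ell$ are connected. The same holds for the arithmetic groups if $\BBB[N]$ is constant on the model \cite[Lemma 2.13]{BP1}.
\item[(d)] The Tate conjecture for homomorphisms of Abelian varieties holds over finitely generated fields of characteristic $p$, by Tate, Zarhin and Mori \cite[XII.2.5]{MB}.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:torus}
For $z\in Z(k)$, the {\bf Frobenius torus} $\TTT_z$ is the identity component of the algebraic subgroup of $\End^0(\BBB_z)^\times$ generated by a Frobenius endomorphism. It is a torus over $\Qq$, and $\TTT_{z,\Qq_\ell}\subset\MMM_\ell^{\mathrm{ar}}$. By a theorem of Serre there is a point $z$ for which this is a maximal torus for all $\ell\in\Ll$. We call such a point {\bf regular}. See \cite[Theorem 5.7]{Chin} for curves, and the proof of \cite[Theorem 4.2]{BP1} for the reduction to curves.
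\end{fact}

\begin{fact}\label{fact:CHT}
Fix $a\ge1$. By the main results of \cite{CHT}, for all large $\ell$ the $\pi_1(Z)$-module $(T_\ell/\ell)^{\otimes a}$ is semisimple and its invariants lift to invariants of $T_\ell^{\otimes a}$. An invariant perfect pairing on a semisimple module stays perfect on the invariants. Hence, for all large $\ell$, the trace form is perfect on $\End_{\pi_1(Z)}(X)$, both for $X=T_\ell$ and for $X=\End(T_\ell)$.
\end{fact}

\begin{fact}\label{fact:comp}
Let $\mathcal W$ be an irreducible lisse $\ol{\Qq}_\ell$-sheaf on a smooth variety over a finite field of characteristic $p$, whose Frobenius eigenvalues are algebraic numbers and units away from $p$. For every field isomorphism $\tau:\ol{\Qq}_\ell\to\ol{\Qq}_{\ell'}$ with $\ell'\in\Ll$ there is an irreducible lisse $\ol{\Qq}_{\ell'}$-sheaf $\mathcal W^\tau$ whose Frobenius polynomials are the images under $\tau$ of those of $\mathcal W$. After a constant twist this is the theorem of Lafforgue, Deligne and Drinfeld \cite[VII.6]{La}, \cite{De12}, \cite[Theorem 1.1]{Dr}.
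\end{fact}

The projector $P_{A,\ell}$ is the orthogonal projection for the trace form. So Fact \ref{fact:CHT} shows that $d(A/K)$ is finite when $K$ is a function field over $k$. For global function fields finiteness follows in the proof of Theorem \ref{thm:FM}. Note that $d_\ell(A/K)$ depends only on the lattice $T_\ell(A)$ and the group $\GGG_{A,\ell}$.

\begin{lemm}\label{lemm:d}
Let $K'/K$ be a separable extension of degree $n$.
\begin{enumerate}
\item[(a)] For $A,A'$ over $K$, the integer $d(A/K)$ divides $d(A\times A'/K)$.
\item[(b)] For $A$ over $K$, the integer $d(A/K)$ divides $n\cdot d(A/K')$.
\item[(c)] For $A$ over $K'$, the integer $d(A/K')$ divides $d(\Res_{K'/K}A/K)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (a) follows by restriction to a diagonal block. On a semisimple $\Gal(K)$-module, the projectors $P$ and $P'$ onto the invariants of $\Gal(K)$ and of $\Gal(K')$ satisfy $P=\frac1n\sum_\sigma\sigma\circ P'$, where $\sigma$ runs through $\Gal(K)/\Gal(K')$. This gives (b). In (c) the Tate module of the Weil restriction is $\bigoplus_\sigma\sigma T_\ell(A)$. If $x$ lies in the block $\End(T_\ell(A))$, then the component of $P(x)$ in that block is $P'(x)/n$.
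\end{proof}

\section{Models of small height}\label{sec:height}

Let $C$ be a smooth projective curve of genus $g_C$ with function field $L$, and let $S\subset C(k)$ be finite. Put $\chi=\max(0,2g_C-2+\#S)$. Let $A/L$ be semistable of dimension $g$, with good reduction outside $S$. Write $\Lie_A$ for the Lie algebra of its N\'eron model, $\omega_A$ for the dual bundle and $h(A)=\deg\omega_A$. This is a non-negative integer, which is unchanged by duality and by isogenies of degree prime to $p$ \cite[Chapters IX and XI]{MB}. Let $F$ be the absolute Frobenius of $C$. We use three standard tools.

First, there is an extension $0\to\omega_A\to H_A\to\Lie_{A^\vee}\to0$ with generic fibre $H^1_{\mathrm{dR}}(A/L)$, on which the Gauss--Manin connection has logarithmic poles along $S$ \cite[Chapters III and VI]{FC}, \cite[\S4]{KT}. Second, a bundle $E$ of rank at most $g$ satisfies
\begin{equation}\label{eq:sun}
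\mu_{\min}(F^*E)\ge p\,\mu_{\min}(E)-(g-1)\chi
\end{equation}
by \cite[Theorem 3.1]{Sun}. Third, a subbundle $\mfn\subset\Lie_A$ that is stable under the $p$-operation $F^*\Lie_A\to\Lie_A$ is the Lie algebra of a subgroup scheme of height one. Write $A/\mfn$ for the quotient. Its Lie algebra is an extension of $F^*\mfn$ by $\Lie_A/\mfn$ (see \cite{Ro}, \cite{Yu}), so that
\begin{equation}\label{eq:quot}
h(A/\mfn)=h(A)-(p-1)\deg\mfn.
\end{equation}

\begin{prop}\label{prop:szpiro}
If $A$ has minimal height in its isogeny class over $L$, then $h(A)\le g(g+1)p^g\chi$.
\end{prop}

\begin{proof}
Let $\mfn$ be the maximal destabilizing subbundle of $\Lie_A$. If its slope exceeds $g\chi$, then the map $F^*\mfn\to\Lie_A$ vanishes by \eqref{eq:sun}, and \eqref{eq:quot} contradicts minimality. Thus $\mu_{\max}(\Lie_A)\le g\chi$. The same holds for $A^\vee$, which also has minimal height.

Let $\mu_1>\dots>\mu_s$ be the Harder--Narasimhan slopes of $\omega_A$, and put $\mu_{s+1}=0$. It suffices to prove
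$$\mu_i\le p\max(\mu_{i+1},0)+(g+1)\chi\qquad(1\le i\le s).$$
Suppose that this fails for $i$, and let $E\subset\omega_A$ be the $i$-th step of the filtration. Then $\deg E>0$ and $\mu_{\min}(E)>\mu_{\max}(H_A/E)+\chi$. Hence the linear map $E\to(H_A/E)\otimes\Omega_C(\log S)$ vanishes, and $E$ is horizontal. Let $\mfn\subset\Lie_A$ be the annihilator of $E$. By \eqref{eq:sun}, all slopes of $F^*\mfn$ exceed $-\mu_i=\mu_{\max}(\Lie_A/\mfn)$. So $\mfn$ is stable under the $p$-operation, and we obtain an isogeny $\varphi:A\to A_1=A/\mfn$.

Over $L$, the horizontal map $\varphi^*:H_{A_1}\to H_A$ has a kernel of dimension $\rk\mfn$, by Dieudonn\'e theory. It maps $\omega_{A_1}$ onto $E$, with a kernel of the same dimension. Therefore $\omega_{A_1}=(\varphi^*)^{-1}(E)$ is horizontal, and the Kodaira--Spencer class of $A_1$ vanishes.

Let $t\in L$ be a separating element. Then $d/dt$ lifts to a vector field $\partial$ on $A_1$, which we may take tangent to the zero section. The field $\partial^p$ is vertical and vanishes at the origin, so $\partial^p=0$. By Cartier descent, $A_1$ is defined over $L^p$. In other words $A_1\cong A_2^{(p)}$ for an Abelian variety $A_2/L$, which is isogenous to $A$. As $\deg\mfn=\deg E-h(A)$, equation \eqref{eq:quot} gives
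$$h(A_2)=\frac{h(A_1)}p=h(A)-\frac{p-1}p\deg E<h(A).$$
This is a contradiction.
\end{proof}

For the rest of this section and in the next one, $K=k(t)$.

\begin{defi}
For a continuous representation $\rho$ of $\Gal(K)$ we put
$$\kappa(\rho):=\sup_L\frac{\deg\mfd_{L/K}}{[L:K]},$$
where $L$ runs through the finite extensions of $K$ fixed by $\ker\rho$ and $\mfd_{L/K}$ is the different. We write $\ad_{A,\ell}$ for the representation of $\Gal(K)$ on $\mfg_{A,\ell}$.
\end{defi}

The quotient in this definition can only grow with $L$. We have $\kappa(\rho\oplus\rho')\le\kappa(\rho)+\kappa(\rho')$, and the Hurwitz formula gives $\kappa(\rho)\ge1$ if $\rho$ is non-trivial. Suppose two Abelian varieties have the same simple isogeny factors over a finite Galois extension. Over that extension their $\ell$-adic representations have the same kernel, so their adjoint representations over the ground field are isomorphic.

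\begin{lemm}\label{lemm:simple}
Let $A$ be a simple Abelian variety over a finite extension $L$ of $K$, and let $v$ be a place of $L$. If the inertia group at $v$ acts unipotently (respectively trivially) on a non-zero $\Gal(L)$-submodule of $V_\ell(A)$, then $A$ has semistable (respectively good) reduction at $v$.
\end{lemm}

\begin{proof}
Descend $A$, its endomorphisms and $v$ to a global function field. The sum of all submodules with the given property is stable under the arithmetic Galois group and under its commutant. By Fact \ref{fact:mono} it equals $\epsilon V_\ell(A)$ for a non-zero idempotent $\epsilon\in E\otimes\Qq_\ell$, where the number field $E$ is the center of $\End^0(A)$.

An element $\sigma$ of the inertia group acts on the special fibre of the semistable model over an extension of $L$, and so does $\End(A)$. Hence $\tr(f(\sigma-1)\mid V_\ell(A))$ is rational for all $f\in E$; cf.~\cite[IX, \S4]{SGA7}. It therefore equals $\tr_{E/\Qq}(af)$ for some $a\in E$. This linear form vanishes on $\epsilon(E\otimes\Qq_\ell)$, so $a=0$. Thus every $\sigma$ has trace $2\dim A$, the inertia group is unipotent, and $A$ is semistable at $v$. In the second case, the rational character group of the toric part at $v$ is an $E$-vector space whose $\epsilon$-part is zero. So it is zero.
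\end{proof}

\begin{prop}\label{prop:model}
Fix $g$. There are an integer $c\ge1$ and finitely many varieties, each carrying a principally polarized Abelian scheme, with the following property. For every $A/K$ of dimension $g$ with $\mfg_{A,\ell}\ne0$, one of these varieties has a $K$-point $x$ whose fibre $B$ satisfies the following.
\begin{enumerate}
\item[(a)] We have $\ad_{B,\ell}\cong\ad_{A,\ell}$ for all $\ell\in\Ll$.
\item[(b)] The integer $d(A/K)$ divides $c\cdot d(B/K)$.
\item[(c)] We have $h(x)\le c\cdot\kappa(\ad_{B,\ell})$ for all odd $\ell\in\Ll$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an odd $\lambda\in\Ll$ and put $\kappa=\kappa(\ad_{A,\lambda})\ge1$. In this proof, bounds depend only on $g$, $p$ and $\lambda$.

\emph{Step 1: a semistable twist.} Let $\Gamma=G_{A,\lambda}(K)$, let $\Phi$ be the kernel of its action on $\mfg_{A,\lambda}$, and let $\Gamma_1$ be the kernel of its action on $A[\lambda]$. The group $\Phi$ is finite because $\mfg_{A,\lambda}$ is semisimple, and $\Gamma_1$ is torsion free. Both are normal, so they generate a direct product $\Phi\times\Gamma_1$. Let $K'\subset K_1$ be the fixed fields of $\Phi\times\Gamma_1$ and of $\Gamma_1$. They are Galois over $K$ of bounded degree.

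Let $S$ be the set of places of $K'$ at which the projection $\Gal(K')\to\Gamma_1$ ramifies. This projection has the same kernel as $\ad_{A,\lambda}$, so $S$ is stable under $\Gal(K'/K)$. Its inertia groups are quasi-unipotent and trivial modulo $\lambda$, hence unipotent. At the places of $S$ they are infinite and tame. Therefore
$$[K':K]\,\kappa=\deg\mfd_{K'/K}+\#S.$$
Let $\Omega$ be the maximal tame extension of $K'$ unramified outside $S$. It is Galois over $K$, and
\begin{equation}\label{eq:omega}
\deg\mfd_{L/K}\le[L:K]\,\kappa\quad\text{for all finite $L/K$ contained in $\Omega$}.
\end{equation}

Let $A_i$ run through the simple factors of $A_{K_1}$, with multiplicities. The action of $\Gal(K_1)$ on $V_\lambda(A_i)$ extends to $\Gal(K')$ through the projection to $\Gamma_1$, and this extension embeds in $V_\lambda(\Res_{K_1/K'}A_i)$. By Lemma \ref{lemm:simple}, the Weil restriction has a simple factor $A_i'$ which is semistable with good reduction outside $S$. By adjunction $A_i$ is a quotient of $A'_{i,K_1}$. Let $A'/K'$ have minimal height in the isogeny class of $\prod A_i'$. Its dimension is bounded, its torsion prime to $p$ is rational over $\Omega$, and $h(A')=O(\kappa)$ by Proposition \ref{prop:szpiro}. Over $K_1$ it has the same simple factors as $A$, and there is an isogeny $A'_{K_1}\to A_{K_1}\times A_0$ for some $A_0$.

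In particular $\Gal(\Omega)$ acts trivially on $\ad_{A,\ell}$ for every $\ell\in\Ll$, so that $\kappa(\ad_{A,\ell})\le\kappa$. Since $\lambda$ was arbitrary, $\kappa(\ad_{A,\ell})=\kappa$ for all odd $\ell\in\Ll$.

\emph{Step 2: the variety $B$.} The part prime to $p$ of the kernel of the last isogeny is defined over $K_1\cap\Omega$. Let $A''$ be the quotient of $A'$ by it, and let $K_2=(K_1\cap\Omega)(A''[N])$. Put
$$B=\Res_{K_2/K}(A''\times A''^\vee)^4.$$
It has bounded dimension, and it is principally polarized by Zarhin's trick. It has the same simple factors as $A$ over a finite Galois extension, which proves (a). Over $K_1K_2$, the Tate modules of $A$ are direct summands of those of $A''$. By Fact \ref{fact:mono}(c) we have $d(A''/K_1K_2)=d(A''/K_2)$. So Lemma \ref{lemm:d} gives (b).

\emph{Step 3: the point $x$.} Let $\Delta=\Sp_{2\dim B}(\Zz/N)$, and let $Q$ be the variety of tuples of pairwise distinct scalars indexed by $\Delta$. The group $\Delta$ acts freely on $\AAA\times Q$, and the universal Abelian scheme descends to $(\AAA\times Q)/\Delta$. The field $L=K(B[N])$ lies in $\Omega$ and has bounded degree. By \eqref{eq:omega} its genus is $O(\kappa)$. By Riemann--Roch there is a function $f\in L$ of degree $O(\kappa)$ with distinct values on an unramified fibre of $L/K$. Its conjugates are distinct. Adding suitable constants to them, one for each coset of $\Gal(L/K)$ in $\Delta$, we get a $\Gal(L/K)$-equivariant point of $Q(L)$ of height $O(\kappa)$.

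The variety $B_L$ is semistable and $h(B_L)=O(h(A'))$. Since the Hodge line bundle is ample on the minimal compactification of $\AAA$ \cite[Chapter V]{FC}, the equivariant point of $\AAA(L)$ defined by $B_L$ has height $O(\kappa)$. The two points together define the required $x$, and (c) follows.
\end{proof}

\section{Ramification along generic curves}\label{sec:ram}

For a map $f$ from a smooth projective curve and a closed subscheme $W$ not containing its image, $\deg f^*W$ denotes the length of $f^{-1}(W)$.

\begin{lemm}\label{lemm:sheets}
Let $X$ be a normal projective variety, $H$ an ample divisor, $W\subsetneq X$ a closed subscheme and $R\ge1$ an integer. There is an $\eta>0$ with the following property. Let $\pi:X'\to X$ be the normalization in a finite Galois extension. Let $W'$ be an open and closed subscheme of $\pi^{-1}(W)$ that contains at most a proportion $\eta$ of the points of each fibre of $\pi$. Then
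$$R\cdot\deg f^*W'\le\deg f^*\pi^*H$$
for all maps $f$ from smooth projective curves to $X'$ whose image is not contained in a certain proper closed subset.
\end{lemm}

\begin{proof}
Let $n=\dim X$. Replace $X$ by its normalized blow-up along $W$, and $X'$ by the corresponding normalization. Then $W$ and $W'$ become Cartier divisors, and $H$ becomes nef and big. Choose a very ample $M$ such that $M-H$ and $M+W$ are very ample. We omit $\pi^*$ from the notation, and put $e=\deg\pi$.

The sum of the $e$ Galois translates of $W'$ is at most $\eta e\,\pi^*W$. Hence $(W'\cdot M^{n-1})\le\eta e\,(W\cdot M^{n-1})_X$. The divisors $W'$ and $\pi^*W$ agree near $W'$. So for $0\le j<Rm$, multiplication by general sections gives
$$h^0(W',mH-jW')\le h^0(W',(R+1)mM).$$
Summing over $j$, we see that $H^0(X',mH-RmW')$ has codimension at most
$$\Bigl(\frac{\eta eR(R+1)^{n-1}(W\cdot M^{n-1})_X}{(n-1)!}+o(1)\Bigr)m^n$$
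in $H^0(X',mH)$ as $m\to\infty$. The latter space has dimension $(e(H^n)_X/n!+o(1))m^n$. If $\eta$ is small in terms of $X,H,W,R$, then $m(H-RW')$ is linearly equivalent to an effective divisor for large $m$. We exclude its support and the exceptional locus of the blow-up.
\end{proof}

\begin{fact}\label{fact:abh}
Let $X$ be smooth and $D=\sum D_i$ a strict normal crossings divisor. Let $X'\to X$ be a normal Galois cover, \'etale outside $D$, whose inertia groups along $D$ are $\lambda$-groups for some $\lambda\in\Ll$. Fix a generator of $\Zz_\lambda(1)$. Abhyankar's lemma gives the following.
\begin{enumerate}
\item[(a)] The irreducible components of the preimage of $D_i$ are pairwise disjoint.
\item[(b)] Each point $x'$ over $D_i$ determines a local monodromy element $t_i(x')$, which is locally constant in $x'$. The elements $t_i(x')$ commute and generate the stabilizer of $x'$.
\item[(c)] If a germ of curve meets the $D_i$ with multiplicities $n_i$, then the inertia group of its lift through $x'$ is generated by $\prod t_i(x')^{n_i}$.
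\end{enumerate}
\end{fact}

\begin{prop}\label{prop:ram}
Let $Z$ be a smooth variety of positive dimension and $\lambda\in\Ll$. Let $\rho$ be a continuous irreducible $\Qq_\lambda$-representation of $\pi_1(Z)$ of dimension less than $\lambda-1$, with algebraic monodromy group $\MMM$. Let $(x_n)$ be a generic sequence in $Z(K)$. Suppose that each $x_n^*\rho$ has a non-zero invariant vector and that its image meets every component of $\MMM$. Then $\kappa(x_n^*\rho)=o(h(x_n))$.
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence. Put $h_n=h(x_n)$ and choose a stable lattice $\Lambda$.

\emph{Step 1: the tower.} Apply de Jong's equivariant theorem \cite[Theorem 7.3]{dJ} to the cover of $Z$ trivializing $\Lambda/\lambda$. We obtain a smooth projective variety $X$ with a faithful action of a finite group $\Delta$, and a $\Delta$-stable strict normal crossings divisor $D=\sum D_i$, with the following properties. The open set $X\setminus D$ maps equivariantly to that cover. The extension $k(X)^\Delta/k(Z)$ is finite and purely inseparable. An element of $\Delta$ that fixes a point preserves each $D_i$ through it.

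Replacing $K$ by $K^{1/p^a}\cong K$ for a fixed $a$ leaves $\kappa$ unchanged and multiplies heights by a constant. So we may assume that $x_n$ lifts to $X/\Delta$. It then gives an equivariant map $f_n:C_n\to X$ of height $O(h_n)$, where $C_n\to\mathbb P^1$ is a connected Galois cover whose group is contained in $\Delta$.

Let $X_m\to X$ be the normal cover trivializing $\Lambda/\lambda^m$. Let $\Pi$ be the Galois group of the tower $(X_m)$ over $X/\Delta$, and $\Pi_1=\ker(\Pi\to\Delta)$. The group $\Pi_1$ is pro-$\lambda$, and $\rho$ embeds it as an open subgroup of $\rho(\pi_1(Z))$. Lift $f_n$ to a compatible system of connected curves $C_{n,m}\to X_m$. Their Galois group $\Gamma_n\subset\Pi$ over $\mathbb P^1$ fixes a primitive vector $u_n\in\Lambda$.

By compactness we may assume that $u_n\to u\ne0$ and that the stabilizer of $u$ meets every component of $\MMM$. Then $\MMM^\circ u=\MMM u$ spans the representation. Hence so does $Ou$ for every non-empty open $O\subset\Pi_1$. It follows that
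\begin{equation}\label{eq:small}
\lim_{m\to\infty}\mu\{g\in\Pi_1:\zeta gu\equiv gu\bmod\lambda^m\}=0\quad\text{for all $\zeta\in\Pi$ with $\rho(\zeta)\ne1$}.
\end{equation}

\emph{Step 2: elements of finite order.} For $w\in C_n(k)$ and $\sigma\in\Delta$, let $i_w(\sigma)$ be the usual ramification number $w(\sigma\varpi-\varpi)$, with $\varpi$ a uniformizer, if $\sigma$ lies in the inertia group of $w$. Put $i_w(\sigma)=0$ otherwise. Let $\sigma$ have order prime to $\lambda$ and act non-trivially on $\Lambda/\lambda$. We claim that
\begin{equation}\label{eq:finite}
\sum_wi_w(\sigma)=o(h_n).
\end{equation}
Let $W\subsetneq X$ be the fixed scheme of $\sigma$. Its ideal is generated by the functions $\sigma f-f$. So $i_w(\sigma)$ is at most the multiplicity of $f_n^*W$ at $w$.

Let $x'\in X_m$ lie over $W$. The stabilizer of $x'$ in $\Gal(X_m/(X/\Delta))$ surjects onto the stabilizer of its image in $\Delta$. The kernel is a $\lambda$-group generated by the $t_i(x')$, and it is central because the $D_i$ are preserved. Hence $\sigma$ has a unique lift $\zeta(x')$ of order prime to $\lambda$ that fixes $x'$. The preimage of $W$ is thus the disjoint union of the fixed loci of such lifts, and $\zeta(x')$ is locally constant.

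Let $W'_m$ be the open and closed part where $\zeta(x')$ fixes $u$ modulo $\lambda^m$. By Schur--Zassenhaus, all $\zeta(x')$ are $\Pi_1$-conjugate to the image of a single $\zeta\in\Pi$. So the proportion of $W_m'$ in each fibre tends to zero by \eqref{eq:small}. Given $R$, fix $m$ such that Lemma \ref{lemm:sheets} applies, and take $n$ so large that $u_n\equiv u\bmod\lambda^m$.

If $i_w(\sigma)>0$, then the inertia group of any point of $C_{n,m}$ over $w$ contains a lift of $\sigma$ of order prime to $\lambda$. This lift comes from $\Gamma_n$, so the point maps to $W'_m$. Since the sequence is generic, Lemma \ref{lemm:sheets} applies to $C_{n,m}$ for large $n$. Dividing by the degree of $C_{n,m}\to C_n$, we get $R\sum_wi_w(\sigma)\le\deg f_n^*H$. This proves \eqref{eq:finite}.

\emph{Step 3: infinite inertia.} We claim that only $o(h_n)$ points $w\in C_n$ have infinite inertia under $\rho$. Such a point maps to $D$. Let $\nu=(n_i)$ be its vector of multiplicities. Given $R_0$, at most $O(h_n)/R_0$ points have $\sum n_i>R_0$. So we may fix $\nu$, and also a connected component $W$ of $\bigcap_{n_i>0}D_i$ containing the image of $w$.

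On the preimage of $W$ in $X_m$, the element $t^\nu=\prod t_i^{n_i}$ is locally constant. Its values are the conjugates of a single $\zeta\in\Pi_1$. By Fact \ref{fact:abh}(c) we have $\zeta\ne1$, and $t^\nu$ fixes $u_n$ at all points of $C_{n,m}$ over $w$. Now \eqref{eq:small} and Lemma \ref{lemm:sheets} prove the claim exactly as in Step 2.

\emph{Step 4: conclusion.} Let $S_n$ be the set of places of $K$ ramified in $x_n^*\rho$. The group $\GL(\Lambda)$ has no element of order $\lambda$, and its finite subgroups inject modulo $\lambda$. So a place with finite non-trivial inertia is counted in Step 2, and $\#S_n=o(h_n)$.

Let $L_n\subset k(C_n)$ be the field cut out by $x_n^*\rho$ modulo $\lambda$. By \cite[IV, Propositions 3 and 4]{SeLF}, the degree of $\mfd_{L_n/K}$ is at most $\sum_{w,\sigma}i_w(\sigma)$, where $\sigma$ runs through the elements acting non-trivially on $\Lambda/\lambda$. If the order of $\sigma$ is divisible by $\lambda$, then $i_w(\sigma)\le1$, and $i_w(\sigma)=0$ unless $w$ lies over $S_n$. The other terms are covered by \eqref{eq:finite}. The rest of the tower is tame over $L_n$. Hence $\kappa(x_n^*\rho)\le\deg\mfd_{L_n/K}+\#S_n=o(h_n)$.
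\end{proof}

\section{Removing a factor of the monodromy}\label{sec:factor}

Let $\BBB$ be a principally polarized Abelian scheme with level $N$ structure over a smooth variety $Z$ of positive dimension. We keep the notation of Section \ref{sec:prelim}.

\begin{defi}\label{def:rational}
A family of decompositions into ideals $\mfm_\ell=\mfm_{1,\ell}\oplus\mfm_{2,\ell}$, for $\ell\in\Ll$, is {\bf rational} if the following holds. For every regular point $z$ there are $\Qq$-subspaces $\mft_1,\mft_2$ of $\Lie\TTT_z$ such that $\mft_i\otimes\Qq_\ell=(\Lie\TTT_z\otimes\Qq_\ell)\cap\mfm_{i,\ell}$ for $i=1,2$ and all $\ell\in\Ll$.
\end{defi}

\begin{prop}\label{prop:factor}
Suppose given a rational decomposition and a finite set $\Sigma_0\subset\Ll$. There are a finite set $\Sigma\subset\Ll\setminus\Sigma_0$, a dominant generically finite morphism $Z'\to Z$ from a smooth variety, and an Abelian scheme $\BBB'/Z'$ with the following property. For each $\ell\in\Ll\setminus\Sigma$ there is a $\Zz_\ell$-linear isomorphism $\iota:T_\ell(\BBB)\to T_\ell(\BBB')$ such that the monodromy Lie algebra of $\BBB'\times\BBB$ over $Z'$ is
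$$\{(\iota X_1\iota^{-1},X_1+X_2):X_1\in\mfm_{1,\ell},\ X_2\in\mfm_{2,\ell}\}.$$
\end{prop}

We enlarge $\Sigma_0$ to contain the divisors of $N$. Let $\mathscr C_\ell$ be the centralizer of $\mfm_{1,\ell}$ in $\Sp(V_\ell)$. It is normalized by $\pi_1(Z)$. Let $\Sigma\subset\Ll\setminus\Sigma_0$ be finite and $s\in\prod_{\ell\in\Sigma}\mathscr C_\ell(\Qq_\ell)$. The stabilizer of the lattices $s_\ell T_\ell$ defines a connected finite \'etale cover $Z_s\to Z$. Over $Z_s$ these lattices define a principally polarized Abelian scheme with level structure, related to $\BBB$ by a quasi-isogeny supported on $\Sigma$. So we have a morphism $Z_s\to\AAA\times Z$. Let $Y_\Sigma$ be the closure of the union of the images of all $Z_s$.

Choose $\Sigma$ and an irreducible component $Y$ of $Y_\Sigma$ such that $\dim Y$ is as large as possible. From now on we consider only those $s$ for which $Z_s$ maps to $Y$. Their images are dense in $Y$. Let $\BBB'$ be the pullback to $Y$ of the universal Abelian scheme, with Tate modules $T'_\ell\subset V'_\ell$.

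The generic fibre of $Y\to Z$ has a dense set of separable points, so it is geometrically reduced. The locus where the $p$-divisible groups of $\BBB$ and $\BBB'$ are geometrically isomorphic is constructible, because a $p$-divisible group of given height is determined by a fixed truncation \cite[Corollary 1.7]{Oo}. This locus contains the image of every $Z_s$. Hence there is a dense open $Y^\circ\subset Y$ which is smooth over $Z$ and on which the two $p$-divisible groups are isomorphic at each point of $Y^\circ(k)$.

Let $\mfj_\ell\subset\End(V_\ell')\oplus\End(V_\ell)$ be the monodromy Lie algebra of $\BBB'\times\BBB$ over $Y^\circ$. It is semisimple and surjects onto $\mfm_\ell$. Hence it is a direct sum of ideals
$$\mfj_\ell=\mfn_\ell\oplus\mfm'_{1,\ell}\oplus\mfm'_{2,\ell},$$
where $\mfn_\ell$ is the kernel and $\mfm'_{i,\ell}$ maps isomorphically to $\mfm_{i,\ell}$. For $\ell\notin\Sigma$, the quasi-isogeny over $Z_s$ gives an isomorphism $\iota_s:T_\ell\to T'_\ell$. If $Z_s$ meets $Y^\circ$, then restriction to $Z_s$ shows that $\mfj_\ell$ contains the graph $\{(\iota_sX\iota_s^{-1},X):X\in\mfm_\ell\}$. We call $s$ {\bf good} for $\ell$ if the part of this graph over $\mfm_{1,\ell}$ is $\mfm'_{1,\ell}$.

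\begin{lemm}\label{lemm:good}
For each $\ell\in\Ll\setminus\Sigma$, the images of the $Z_s$ with $s$ good for $\ell$ are dense in $Y$.
\end{lemm}

\begin{proof}
We drop the index $\ell$. Fix a regular point $z\in Z$. Choose $y\in\mft_1\cap\End(\BBB_z)$ with non-zero component in each simple ideal of $\mfm_1$. By rationality, $y$ commutes with the groups $\mathscr C_{\ell'}$ for all $\ell'\in\Sigma$. Therefore, at \emph{every} point of $Z_s$ over $z$, it induces an endomorphism of the fibre of $\BBB'$, with the same Rosati norm as $y$.

Endomorphisms of fibres of $\BBB'$ with this norm are represented by a finite unramified $Y$-scheme. Their differences have bounded norm, so for some $m_0$ two distinct ones are never congruent modulo $\ell^{m_0}$. Let $I\to Y$ be the finite \'etale scheme of isomorphisms $\BBB[\ell^{m_0}]\to\BBB'[\ell^{m_0}]$. Let $W_0\subset I$ be the closed subscheme of points over $z$ at which $y$ is carried to the reduction of such an endomorphism. That endomorphism is unique, so it defines $y'\in\End(\BBB'|_{W_0})$. Each $Z_s$ lifts to $I$, and its whole fibre over $z$ maps to $W_0$.

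Curves through $z$ of bounded degree sweep out a dense subset of $Z$. Normalizing them and lifting them to suitable $Z_{s_n}$, we obtain a sequence of curves which is generic in an irreducible component $I_0$ of $I$. By \cite[Theorem 4.1]{dJ} there are a smooth projective $X$ and an open $X^\circ\subset X$ that is an alteration of $I_0$, such that $X\setminus X^\circ$ and the preimage of $W_0$ together form a strict normal crossings divisor. Let $D_1,\dots,D_r$ be those of its components that meet $X^\circ$.

Lift the curves to maps $f_n:C_n\to X$, with $C_n$ smooth and projective, of degree $e_n$ over the original curve in $Z$. Isogenies of degree prime to $p$ preserve the height of a semistable Abelian variety. Hence $f_n$ has height $O(e_n)$. On the other hand, the covers $Z_s\to Z$ are \'etale and their fibres over $z$ map to $W_0$. So the points of $C_n$ over $z$ contribute at least $e_n$ to the degree of the pullback of $W_0$. Thus they contribute at least $ae_n$ to $\sum_i\deg f_n^*D_i$, with a constant $a>0$.

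Let $X_m\to X$ be the normal cover trivializing $T/\ell^m$ and $T'/\ell^m$, and let $\Pi\subset\GL(T')\times\GL(T)$ be the Galois group of the tower. Because of the level structure the local monodromy is unipotent, so Fact \ref{fact:abh} applies. Lift each $C_n$ to the tower. The quasi-isogeny then gives a constant isomorphism $\iota_n:T\to T'$, and we may assume $\iota_n\to\iota$. For $X\in\mfm$, let $\psi_n(X)$ be the $\mfn$-component of $(\iota_nX\iota_n^{-1},X)\in\mfj$. The Lie algebra homomorphisms $\psi_n$ converge to the homomorphism $\psi$ defined by $\iota$.

On each component of the preimage of $D_i$ in $X_m$, the endomorphisms $y$ and $y'$ define constant endomorphisms of $T/\ell^m$ and $T'/\ell^m$. Let $W'_{i,m}$ be the union of the components on which $\iota$ intertwines them. It is open and closed in the preimage. If $\iota_n\equiv\iota\bmod\ell^m$, then a point over $z$ of the lift of $C_n$ that lies over $D_i$ lies in $W'_{i,m}$. Comparing $ae_n$ with the height $O(e_n)$, Lemma \ref{lemm:sheets} shows that, for some $i$, the proportion of $W'_{i,m}$ does not tend to zero with $m$.

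Identify $y$ and $y'$ with their values at one point of the tower over $D_i$. We have shown that the equation
$$\iota\,gyg^{-1}\iota^{-1}=g'y'g'^{-1}$$
holds on a set of $(g',g)\in\Pi$ of positive measure, hence on a non-empty open set. Differentiating along $\mfn$, we find that $\mfn$ commutes with $\iota\,gyg^{-1}\iota^{-1}$ for some $g$. As $\mfn$ is semisimple, $\psi(gyg^{-1})=0$. The kernel of $\psi$ is an ideal, so it contains $\mfm_1$.

Finally, $\mfm_1$ has only finitely many representations of a given dimension over $\ol{\Qq}_\ell$, up to isomorphism, and a non-zero one has a non-zero trace form. Since $\psi_n|_{\mfm_1}\to0$, we get $\psi_n|_{\mfm_1}=0$ for large $n$. These $s_n$ are good, and the $Z_{s_n}$ are dense.
\end{proof}

\begin{lemm}\label{lemm:stable}
Let $\ell\in\Ll\setminus(\Sigma\cup\Sigma_0)$, and let $g\in\Sp(V_\ell')$ commute with $\mfm'_{1,\ell}$. Let $Y_g\to Y^\circ$ be the finite \'etale cover defined by the lattice $gT'_\ell$, and let $Y_g\to\AAA\times Z$ be the morphism given by that lattice. Its image is dense in a component of $Y_{\Sigma\cup\{\ell\}}$ of dimension $\dim Y$.
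\end{lemm}

\begin{proof}
All conjugates of $g$ under $\pi_1(Y^\circ)$ commute with $\mfm'_{1,\ell}$. For good $s$ they therefore lie in $\iota_s\mathscr C_\ell(\Qq_\ell)\iota_s^{-1}$, and the points of $Y_g$ over $Z_s$ map to $Y_{\Sigma\cup\{\ell\}}$. These points are dense by Lemma \ref{lemm:good}. The morphism is quasi-finite, and $\dim Y_{\Sigma\cup\{\ell\}}\le\dim Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:factor}]
Choose a point $y_0\in Y^\circ$ that is regular for $\BBB'\times\BBB$, with Frobenius torus $\TTT$. Its image $z_0\in Z$ is regular for $\BBB$. Let $\TTT'$ be the identity component of the kernel of $\TTT\to\TTT_{z_0}$. This torus lies in $\End^0(\BBB'_{y_0})^\times$. It preserves the polarization, since the two multipliers agree on $\TTT$. For every $\ell$ it centralizes $\mfm'_{1,\ell}\oplus\mfm'_{2,\ell}$, and its Lie algebra contains a Cartan subalgebra of $\mfn_\ell$. Fix a prime $\ell_0\in\Ll\setminus(\Sigma\cup\Sigma_0)$ at which $\TTT$ splits.

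\emph{Step 1: $\mfm'_{2,\ell}$ acts trivially on $V'_\ell$.} First let $\ell=\ell_0$. For a subvariety of $\AAA\times Z$ dominating $Z$, consider in its generic monodromy Lie algebra the ideal that maps isomorphically to $\mfm_\ell$. On this ideal the ratio of the operator norms on $T'_\ell$ and on $T_\ell$ is bounded. By Lemma \ref{lemm:stable}, the varieties $Y_g$ dominate only finitely many subvarieties. So $\|g^{-1}X'g\|$ is bounded for each $(X',X)\in\mfm'_{2,\ell}$, as $g$ runs through the elements allowed in that lemma. The algebra $\mfm'_{2,\ell}$ is split. Take for $(X',X)$ a root vector, and for $g$ the action on $V'_\ell$ of the values of its coroot. It follows that $X'=0$, and the claim holds for $\ell_0$.

Let $\mft'_2$ be the set of elements of $\Lie\TTT$ that lie over $\mft_2$ and are orthogonal to $\Lie\TTT'$ for the trace form. This form is defined over $\Qq$ and is non-degenerate on the Lie algebra of any subtorus. An element commuting with a semisimple Lie algebra is orthogonal to it. Hence $\mft'_2\otimes\Qq_\ell$ is a Cartan subalgebra of $\mfm'_{2,\ell}$ for every $\ell$. It acts trivially on $V'_{\ell_0}$, hence on every $V'_\ell$. This proves the claim.

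\emph{Step 2: a Hecke symmetry at $y_0$.} Choose a cocharacter $\nu$ of $\TTT'_{\Qq_{\ell_0}}$ that separates the distinct weights of $\TTT'$ on $V'_{\ell_0}$. By finiteness of class numbers of tori, a power of $\nu(\ell_0)$ agrees with some $\gamma\in\TTT'(\Qq)$ modulo any given compact open subgroup of the finite adelic points. So we may take $\gamma$ to be a unit of $\End(\BBB'_{y_0})[1/\ell_0]$ that is trivial on the level structure. Each positive power of $\gamma$ has the same centralizer in $\End(V'_\ell)$ as $\TTT'$, for all $\ell$.

By Serre--Tate theory, $\gamma$ acts on the completion of $\AAA\times Z$ at $y_0$, trivially on the second factor. Let $\widehat Y$ be the completion of $Y$ at $y_0$. Lemma \ref{lemm:stable}, applied to the powers of $\gamma$, shows that all $\gamma^j\widehat Y$ are branches of $Y_{\Sigma\cup\{\ell_0\}}$ at $y_0$. There are finitely many such branches. After replacing $\gamma$ by a power, we have $\gamma\widehat Y=\widehat Y$.

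Since $Y^\circ$ is smooth over $Z$, the fixed scheme of $\gamma$ in $\widehat Y$ is defined by $\dim Y-\dim Z$ equations. It is the locus to which $\gamma$ deforms, so it is a completion of the scheme of endomorphisms of $\BBB'$ over $Y^\circ$. Hence there is a normal variety $Z'$, quasi-finite over $Y^\circ$ and with a point $z'$ over $y_0$, such that $\dim Z'\ge\dim Z$ and $\gamma\in\End^0(\BBB'_{Z'})$.

Take a normal variety mapping to $Z'$, with $z'$ in the image. Its monodromy Lie algebra for $\BBB'\times\BBB$ is semisimple and centralizes $\TTT'$. Its projection to $\mfn_\ell$ therefore lies in a Cartan subalgebra and vanishes. So
\begin{equation}\label{eq:inside}
\text{this Lie algebra is contained in }\mfm'_{1,\ell}\oplus\mfm'_{2,\ell}.
\end{equation}

\emph{Step 3: $Z'$ dominates $Z$.} Suppose that the fibre of $Z'$ over $z_0$ contains a curve through $z'$. By \eqref{eq:inside}, $\BBB'$ has finite monodromy on its normalization. On a finite cover the $\ell_0$-adic Tate module is constant, so by Fact \ref{fact:mono}(d) the family is isogenous to a constant one, with fibre $B_0$ say. Its fibres are then quotients of $B_0$ by subgroups of a fixed order.

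All these fibres have $p$-divisible group $\BBB_{z_0}[p^\infty]$. The $\Zz_p$-module of homomorphisms $B_0[p^\infty]\to\BBB_{z_0}[p^\infty]$ is finitely generated, and the kernel of an isogeny of degree $p^a$ depends only on its class modulo $p^{a+1}$. So only finitely many subgroups occur. An Abelian variety has only finitely many principal polarizations up to isomorphism \cite[Theorem 18.1]{Mi}. Thus the curve has finite image in $\AAA\times Z$, which is a contradiction.

The fibre over $z_0$ therefore has dimension zero at $z'$, and $Z'\to Z$ is dominant and generically finite. Replace $Z'$ by its smooth locus. Its monodromy Lie algebra surjects onto $\mfm_\ell$, so by \eqref{eq:inside} it equals $\mfm'_{1,\ell}\oplus\mfm'_{2,\ell}$. For $\ell\notin\Sigma$, let $\iota$ be a parallel transport of $\iota_s$ for a good $s$. Step 1 and Lemma \ref{lemm:good} give the asserted description.
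\end{proof}

\section{Proof of the main results}

\begin{thm}\label{thm:main}
The integer $d(A/K)$ is bounded in terms of $g,\gamma,p$, as $K$ runs through the function fields of curves over $k$ of gonality at most $\gamma$ and $A/K$ through the Abelian varieties of dimension at most $g$.
\end{thm}

\begin{proof}
A non-constant function of minimal degree is separating. So by Lemma \ref{lemm:d}(c) we may assume $K=k(t)$. We prove by induction on $r$ that, for every $g$, the integer $d(A/K)$ is bounded when $\dim A\le g$ and $\dim\mfg_{A,\ell}\le r$. For $r=0$ the Galois action is trivial over $K(A[N])$, and Lemma \ref{lemm:d}(b) applies.

Suppose that the assertion holds for $r-1$ and fails for $r$. Proposition \ref{prop:model} gives $K$-points $x_n$ on one of its varieties whose fibres $B_n$ satisfy $\dim\mfg_{B_n,\ell}=r$ and $d(B_n/K)\to\infty$. Take a minimal closed subset containing infinitely many $x_n$, and let $Z$ be its smooth locus. We may assume that $(x_n)$ is generic in $Z$. As $r\ge1$, we have $\dim Z\ge1$.

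Let $\BBB/Z$ be the Abelian scheme, and fix $\lambda\in\Ll$ with $\lambda>(2\dim B_n)^2+1$. We may assume that the image of $\Gal(K)$ in the component group of $\MMM_\lambda$ is the same for all $n$. Replacing $Z$ by the corresponding \'etale cover, we may assume that this image is everything. We still have
\begin{equation}\label{eq:hk}
h(x_n)=O(\kappa(\ad_{B_n,\lambda})).
\end{equation}

\emph{Step 1: a compatible system.} Let $U_{\ell,n}$ be the $\pi_1(Z)$-submodule of $\End(V_\ell)$ generated by the invariants of $\Gal(K)$ acting through $x_n$. It is a sum of isotypic components. So we may assume that $U_{\lambda,n}$ does not depend on $n$.

Take a model of $\BBB/Z$ over a finite field so large that Frobenius preserves each geometric isotypic component of $\End(V_\ell)\otimes\ol{\Qq}_\ell$, for all $\ell$. This is possible because their number is bounded. Then $U_{\ell,n}\otimes\ol{\Qq}_\ell$ is the sum of the arithmetic irreducible constituents $\mathcal W$ for which $x_n^*\mathcal W$ has non-zero geometric invariants.

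The sheaf $x_n^*\mathcal W$ is pure of weight zero on a curve over some $\Ff_Q$. By \cite{De80} it has non-zero geometric invariants if and only if its $L$-function has a pole of absolute value $Q^{-1}$. This property passes to every companion $\mathcal W^\tau$. The sheaves $\End(V_\ell)$ form a $\Qq$-compatible system, so by Chebotarev's theorem the companions of Fact \ref{fact:comp} match their constituents, with multiplicities. It follows that the Frobenius polynomials of $U_{\ell,n}$ are rational and independent of $\ell$. In particular $U_\ell=U_{\ell,n}$ does not depend on $n$, for any $\ell$.

\emph{Step 2: a rational decomposition.} Let $\mfm_{2,\ell}$ be the kernel of the action of $\mfm_\ell$ on $U_\ell$, and let $\mfm_{1,\ell}$ be the complementary ideal. We show that this decomposition is rational over the cover of $Z$ that trivializes $\BBB[N]$. Let $z$ be a regular point and $\mft=\Lie\TTT_z$. By Fact \ref{fact:mono}(d), the space $\mfz=\mft\cap\End^0(\BBB)$ gives the center of $\Lie\MMM_\ell^{\mathrm{ar}}$ for every $\ell$. Its orthogonal complement $\mfz^\perp$ for the trace form gives the Cartan subalgebra of $\mfm_\ell$.

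A character of $\TTT_z$ is determined by its value on a power of Frobenius that generates $\TTT_z$. So by Step 1 the set of weights of $\TTT_z$ on $U_\ell$ is stable under $\Gal(\Qq)$ and independent of $\ell$. Their common kernel in $\mfz^\perp$ is therefore a $\Qq$-subspace $\mft_2$. We take for $\mft_1$ its orthogonal complement in $\mfz^\perp$.

\emph{Step 3: the dimension drops.} Proposition \ref{prop:ram} applies to each irreducible summand of $U_\lambda$. Hence $\kappa(x_n^*U_\lambda)=o(h(x_n))$. If $\mfg_{B_n,\lambda}$ acts faithfully on $U_\lambda$, then $\ad_{B_n,\lambda}$ embeds in $\End(x_n^*U_\lambda)$, and $\kappa(\ad_{B_n,\lambda})\le\kappa(x_n^*U_\lambda)$. By \eqref{eq:hk} this happens for only finitely many $n$. So we may assume that the image of $\Gal(K)$ in $\GL(U_\lambda)$ has dimension less than $r$.

\emph{Step 4: the induction.} Apply Proposition \ref{prop:factor} with a set $\Sigma_0$ containing $\lambda$. The point $x_n$ lifts to $Z'$ over an extension $K_n/K$ of bounded degree. Let $B'_n$ be the fibre of $\BBB'$ there. After a Frobenius twist we may assume that $K_n/K$ is separable, and after a further bounded extension that $B_n'[N]$ is constant. For $\ell\notin\Sigma$, the isomorphism $\iota$ identifies $\mfg_{B_n',\ell}$ with the projection $\mfg_1$ of $\mfg_{B_n,\ell}$ to $\mfm_{1,\ell}$.

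The algebra $\mfm_{1,\lambda}$ acts faithfully on $U_\lambda$. So the kernel of $\Gal(K_n)$ on $U_\lambda$ acts on $V_\lambda(B_n')$ through a finite group. The kernel of $\Gal(K)$ on $U_\lambda$ is normal, so it acts through a finite group on the induced representation. By Step 3, the monodromy of $\Res_{K_n/K}B'_n$ has dimension less than $r$. The induction hypothesis and Lemma \ref{lemm:d}(c) show that $d(B'_n/K_n)$ is bounded.

Let $Q_\ell$ be the $\pi_1(Z)$-equivariant projector of $\End(V_\ell)$ onto $U_\ell$. For every $x\in\End_{\pi_1(Z)}(\End(T_\ell))$, the number $\tr(Q_\ell x)=\tr(x|U_\ell)$ lies in $\Zz_\ell$. So by Fact \ref{fact:CHT} the projector $Q_\ell$ is integral for almost all $\ell$. It does not depend on $n$.

Let $\ell\notin\Sigma$, and let $P_1$ be the equivariant projector of $\End(V_\ell)$ onto the invariants of $\mfg_1$. Its denominator is $d_\ell(B_n'/K_n)$. The invariants of $\Gal(K)$ lie in $U_\ell$, and on $U_\ell$ the algebra $\mfg_{B_n,\ell}$ acts through $\mfg_1$. Therefore
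$$P_{B_n,\ell}=\frac1e\sum_\sigma\sigma\circ P_1\circ Q_\ell,$$
where $\sigma$ runs through representatives in $\Gal(K)$ of the $e$ elements of $\Gal(K(B_n[N])/K)$. It follows that $\prod_{\ell\notin\Sigma}d_\ell(B_n/K)$ is bounded.

Repeat Step 4 with $\Sigma_0\cup\Sigma$ in place of $\Sigma_0$. The new exceptional set is disjoint from $\Sigma$, so the factors at the primes of $\Sigma$ are bounded as well. Thus $d(B_n/K)$ is bounded, a contradiction.
\end{proof}

Let $c_0(g,\gamma,p)$ be a common multiple of the integers in Theorem \ref{thm:main}, and put $c_1(g,\gamma,p)=c_0(8g^2,\gamma,p)$.

\begin{coro}\label{coro:maschke}
Let $K$ be as in Theorem \ref{thm:main}, let $A/K$ have dimension at most $2g$, and let $\ell\in\Ll$. Let $R\subset\End(T_\ell(A))$ be the $\Zz_\ell$-span of $G_{A,\ell}(K)$, and let $R^\#\subset R\otimes\Qq$ be its dual for the trace of the regular representation. Then $c_1R^\#\subset R$. Moreover, Corollary \ref{int:B} holds.
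\end{coro}

\begin{proof}
As a Galois module under left multiplication, $R\otimes\Qq$ is a direct summand of $V_\ell(A)^{4g}$. So $R$ is a direct summand of $T_\ell(B)$ for some $B$ isogenous to $A^{4g}$. Hence the orthogonal projection $P$ of $\End(R\otimes\Qq)$ onto the algebra of right multiplications has denominator dividing $c_1$. The right multiplications by $R$ form a saturated sublattice of the unimodular lattice $\End(R)$. So $P(\End(R))=R^\#$, and $c_1R^\#\subset R$.

Let $(b_i)$ be a basis of $R$ and $(b_i^*)$ the dual basis. Then $\sum b_ib_i^*=1$ and $\sum ab_i\otimes b_i^*=\sum b_i\otimes b_i^*a$ for $a\in R$, as one checks on matrix algebras. For a $\Zz_\ell$-linear map $f$ between $R$-modules, the map
$$\tilde f=\sum_ib_i\circ f\circ(c_1b_i^*)$$
is therefore $R$-linear, and $\tilde f=c_1f$ if $f$ is already $R$-linear. Applying this to a linear projection of $A[\ell]$ onto a submodule gives Corollary \ref{int:B}(a). For (b), take the ring $R$ of $A\times A'$, and apply the construction to a $\Zz_\ell$-linear lift of a given equivariant map $A[\ell^m]\to A'[\ell^m]$.
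\end{proof}

\begin{lemm}\label{lemm:abelian}
There is an integer $m=m(g,\gamma,p)\ge1$ with the following property. Let $K$ and $A$ be as in Theorem \ref{thm:main}, with $\GGG_{A,\ell}$ connected. Let $\Gamma'$ be a compact subgroup of $\GGG_{A,\ell}(\Qq_\ell)$ containing $\Gamma=G_{A,\ell}(K)$. Then every continuous character $\Gamma'\to\Qq/\Zz$ is killed by $m$.
\end{lemm}

\begin{proof}
After an isogeny, $\Gamma'$ preserves $T=T_\ell(A)$. Put $n=\rk T$ and $P=P_{A,\ell}$, and let $R$ be as above. The semisimple algebra $\mfg_{A,\ell}$ lies in $\ker P$.

\emph{Large primes.} Suppose that $\ell>2n$ and $\ell\nmid c_1(g,n!\gamma,p)$. By Corollary \ref{coro:maschke}, each open subgroup of $\Gamma$ of index at most $n!$ spans a self-dual order of $R\otimes\Qq$. Such an order is maximal. So it equals $R$, and it equals the span of $\Gamma'$. Over an unramified extension of $\Zz_\ell$, the ring $R$ becomes a product of matrix rings.

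The image $\ol\Gamma$ of $\Gamma'$ in $\GL(T/\ell)$ thus acts semisimply, and it has no non-trivial normal $\ell$-subgroup. By Larsen and Pink \cite[Theorem 0.2]{LP}, it has normal subgroups $\Gamma_2\subset\Gamma_1$ such that $[\ol\Gamma:\Gamma_1]\le J(n)$, the quotient $\Gamma_1/\Gamma_2$ is perfect, and $\Gamma_2$ is Abelian of order prime to $\ell$. The centralizer of $\Gamma_2$ has index at most $n!$, because $\ol\Gamma$ permutes its eigenspaces. So $\Gamma_2$ is central in $R/\ell$. The connected semisimple group $\GGG_{A,\ell}$ has determinant one in each matrix factor. Hence $n!$ kills $\Gamma_2$, and $n!\,J(n)!$ kills every character of $\ol\Gamma$.

The graded pieces of the congruence filtration on $\ker(\Gamma'\to\ol\Gamma)$ embed in $(\ker P\cap\End(T))/\ell$. This $\ol\Gamma$-module is semisimple by \cite{Se94}, and it has no invariants by Corollary \ref{int:B}(b) and the integrality of $P$. So no graded piece has a trivial quotient, and every character of $\Gamma'$ factors through $\ol\Gamma$.

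\emph{A fixed prime.} For the finitely many remaining $\ell$, the bound may depend on $\ell$. We first show that the coinvariants $L_\Gamma$ have bounded exponent, for all finitely generated $\Gamma$-stable $\Zz_\ell$-modules $L\subset\ker P$.

The ring $R$ has a basis consisting of elements of $\Gamma$. By Corollary \ref{coro:maschke}, its Gram determinant for the regular trace has bounded valuation. The same is true for the trace on $T$, since on each simple factor the two traces differ by one of finitely many rational numbers. Consider the set of all tuples in $\GL_n(\Zz_\ell)$ that span a subring and whose Gram determinant satisfies this bound. It is compact, and the projector $P(x)=\sum b_ixb_i^*$ varies continuously on it.

At each tuple, $\ker P$ is a semisimple module without invariants. So some $f$ in the augmentation ideal of the $\Zz_\ell$-group ring of the free group acts invertibly on $\ker P$. By compactness we can choose $f$ such that $\det(f|\ker P)$ has bounded valuation. This determinant is a multiple of $\det(f|L)$, so it kills $L/fL$ and $L_\Gamma$.

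Now $\Gamma'$ has a normal uniform open subgroup $U$ of index bounded in terms of $n$ and $\ell$ \cite[Theorems 3.10, 4.5 and 5.2]{DDMS}. Put $L=\log U\subset\mfg_{A,\ell}$. By the Campbell--Hausdorff formula, the group $\exp(\ell^4[L,L])$ is topologically generated by commutators of elements of $\exp(\ell^2L)$, and $\exp$ is additive on $\ell^3L$ modulo this group. So a character of $\Gamma'$ induces a $\Gamma$-invariant additive character of $\ell^3L$. The latter has bounded order, and $\exp(\ell^3L)$ has bounded index in $\Gamma'$.
\end{proof}

\begin{thm}\label{thm:homotheties}
Theorem \ref{int:C} holds.
\end{thm}

\begin{proof}
Replace $K$ by $K(A[N])$. This changes the Galois image by a bounded index, multiplies the gonality at most by a constant, and replaces $q$ by a bounded power. Now $\GGG_{A,\ell}$ is connected, and so is the Zariski closure $\GGG^{\mathrm{geo}}$ of $\Gamma=G_{A,\ell}(kK)$. By Fact \ref{fact:mono}, $\GGG_{A,\ell}=\ZZZ^\circ_{A,\ell}\cdot\GGG^{\mathrm{geo}}$. An element of both factors is a scalar of determinant one on each absolutely irreducible constituent. So the intersection is killed by $e=(2g)!$.

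Let $\phi\in G_{A,\ell}(K)$ be the image of a lift of the Frobenius of $\Ff_q$. Then $\phi^e=zs$ with $z\in\ZZZ^\circ_{A,\ell}(\Qq_\ell)$ and $s\in\GGG^{\mathrm{geo}}(\Qq_\ell)$. Taking determinants on the constituents shows that the eigenvalues of $z$ are units. Hence the closed subgroup $\Gamma'$ generated by $\Gamma$ and $s$ is compact. The group $\Gamma$ is normal in $\Gamma'$ with procyclic quotient. By Lemma \ref{lemm:abelian} we have $s^m\in\Gamma$. Thus $z^m=\phi^{em}s^{-m}$ lies in $G_{A,\ell}(K)$. Since $\phi$ topologically generates $G_{A,\ell}(K)/\Gamma$, this proves (a).

Under condition (H), the group $\ZZZ^\circ_{A,\ell}$ consists of the homotheties \cite[Lemma 4.1]{BP1}. Comparing multipliers for the Weil pairing gives $z^2=q^e$. So $q^{em}\in C_{A,\ell}(K)$. The closure of $q^\Zz$ has index at most $4$ in $\HHH^{(q)}_{A,\ell}$, and (b) follows.
\end{proof}

\section{The Frey--Mazur Conjecture in positive characteristic}

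\begin{thm}\label{thm:FM}
Let $[K:\Ff_q(t)]\le\gamma$ and let $A/K$ have dimension at most $g$. Then $d(A/K)$ is bounded in terms of $g,\gamma,q$. Moreover, Theorem \ref{int:D} holds.
\end{thm}

\begin{proof}
By Lemma \ref{lemm:d}(b) we may pass to separable extensions of bounded degree. So we may assume that $A$ is semistable, that $K$ has constant field $\Ff_Q$ with $Q$ bounded, and that $K$ has a place $v$ of degree one. Let $\phi\in\Gal(K)$ be a Frobenius element at $v$. Its characteristic polynomial on $V_\ell(A)$ has integer coefficients and does not depend on $\ell$, and its roots $\alpha_i$ have absolute value at most $Q$ \cite[IX, \S4]{SGA7}. Put
$$f(X)=\prod_{\alpha_i\ne\alpha_j}(\alpha_jX-\alpha_i)\in\Zz[X].$$
Then $f(1)$ is a non-zero integer of bounded size.

Let $P^{\mathrm{geo}}$ be the projector of $\End(V_\ell(A))$ onto the invariants of $\Gal(kK)$. On its image $\phi$ acts semisimply, by Fact \ref{fact:mono}(a), with eigenvalues among the $\alpha_i/\alpha_j$. Hence
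$$P_{A,\ell}=f(1)^{-1}f(\phi)\circ P^{\mathrm{geo}}.$$
So $d(A/K)$ divides $f(1)\,d(A/kK)$, and Theorem \ref{thm:main} gives the first assertion. The proof of Corollary \ref{coro:maschke} now applies over $K$, with a constant $c_1$ depending on $g,\gamma,q$.

In either case of Theorem \ref{int:D}, let $\ell>\max(c_1,p)$. By Corollary \ref{int:B}(b), an isomorphism $A[\ell]\to A'[\ell]$ lifts to an equivariant map $T_\ell(A)\to T_\ell(A')$. This map is an isomorphism by Nakayama's lemma, which proves (a). In case (b), Fact \ref{fact:mono}(d) shows that $A$ and $A'$ are isogenous.
\end{proof}

\end{document}
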